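\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist{itemsep=2pt,topsep=4pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\ind}{\boldsymbol 1}
\newcommand{\eps}{\varepsilon}
\title{One-Pass Matching-Size Estimation Takes Space\\Quasi-Polynomial in the Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine the space needed to estimate the maximum matching size of
an $n$-vertex graph of maximum degree $\Delta$ in one pass over an
arbitrarily ordered stream. For approximation factors $\alpha$ between
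$\log\Delta$ and a small power of $\Delta$, it is
$\Delta^{\Theta(\log\Delta/\log\alpha)}$ bits, up to a factor $\log n$,
until this quantity becomes nearly linear in $n$. For large constant
$\alpha$ it is $2^{\widetilde\Theta(\log^2\Delta)}$.

In particular, for every fixed $\eps>0$, any constant-factor estimate
requires $n^{1-\eps}$ bits already at degree
$2^{O(\sqrt{\log n\log\log n})}$. Such graphs have $n^{1+o(1)}$ edges,
so storing the whole graph is nearly optimal. By contrast, Farhadi,
Hajiaghayi, and Monemizadeh (2026) showed that $O(\log^2n)$ bits suffice
for a constant factor in random order.

The lower bound follows from a general transfer from local
indistinguishability to streaming. Two graphs of large girth with the
same neighborhood statistics cannot be told apart in one pass once their
copies are mixed with random edges that have a small vertex cover. The
upper bound uses a reweighting process in which each edge depends only
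on edges that arrive after it.
\end{abstract}

\section{Introduction}\label{sec:intro}

What does it cost to estimate the size of a maximum matching when the
order of the edges is not random? For random order the answer is now
known to be very little. Building on Kapralov, Khanna, and
Sudan~\cite{KKS14} and on Kapralov, Mitrovi\'c, Norouzi-Fard, and
Tardos~\cite{KMNT20}, Farhadi, Hajiaghayi, and Monemizadeh~\cite{FHM26}
obtained a constant-factor estimate with $O(\log^2n)$ bits on every
graph.

These estimators sample an edge and explore its surroundings. The
exploration is economical because it is adaptive: most neighbors are
dismissed by a cheap test, and few are examined in depth. With query
access to a graph of maximum degree $\Delta$, a number of queries
polynomial in $\Delta$ suffices~\cite{YYI09,KMNT20}. One might therefore
hope that an arbitrary order costs only a factor
$\operatorname{poly}(\Delta)$ in space, or at least that sparse graphs
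admit estimators with $n^{1-\Omega(1)}$ bits. We show that both hopes
fail, and we identify the correct dependence on the degree.

\subsection{Our result}

Write $\nu(G)$ for the maximum matching size of $G$. An
\emph{$\alpha$-estimator} outputs $\widehat\nu$ with
$\nu(G)/\alpha\le\widehat\nu\le\nu(G)$, with probability at least $2/3$,
for every order of the edges. Let $s^*(n,\Delta,\alpha)$ be the least
number of bits used by a one-pass $\alpha$-estimator for simple
$n$-vertex graphs of maximum degree at most $\Delta$. Logarithms are to
base two.

\begin{theorem}[Main result]\label{thm:main}
Let $2\le\Delta\le n$ and $\alpha\ge2$.
\begin{enumerate}[label=(\alph*)]
\item For every $\eps>0$ there are $c,C>0$ such that, whenever
$\Delta\ge(\alpha\log\Delta)^C$,
\[
 s^*(n,\Delta,\alpha)\ \ge\
 \min\bigl\{n^{1-\eps},\ \Delta^{c\log\Delta/\log(\alpha\log\Delta)}\bigr\}.
\]
This holds even if the graph is promised to be bipartite.
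\item Whenever $144\le\alpha\le\Delta$,
\[
 s^*(n,\Delta,\alpha)\ \le\ \Delta^{O(\log\Delta/\log\alpha)}\log n .
\]
\end{enumerate}
\end{theorem}

The two exponents agree up to a constant factor once
$\alpha\ge(\log\Delta)^{\Omega(1)}$. For constant $\alpha$ they differ
by a factor $O(\log\log\Delta)$. Substitution locates the degree at
which the problem passes from subpolynomial to nearly linear space.

\begin{corollary}[The degree threshold]\label{cor:threshold}
Fix $\alpha\ge144$ and $\eps>0$. If $\Delta=2^{o(\sqrt{\log n})}$, then
$n^{o(1)}$ bits suffice for an $\alpha$-estimate. For some
$\Delta=2^{O(\sqrt{\log n\log\log n})}$ and all large $n$, at least
$n^{1-\eps}$ bits are necessary. Hence no one-pass constant-factor
estimator uses $m^{1-\Omega(1)}\operatorname{polylog}n$ bits on all
graphs with $m$ edges.
\end{corollary}

By K\H{o}nig's theorem, the lower bounds also hold for the size of a
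minimum vertex cover. Table~\ref{tab:comparison} lists the relevant
earlier bounds.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}llll@{}}
\toprule
Result & Order & Approximation & Space (bits)\\
\midrule
\cite{FHM26} & Random & $O(1)$ & $O(\log^2n)$\\
\cite{AKL17} & Arbitrary & $O(\alpha)$ & $\widetilde O(n/\alpha^2)$\\
\cite{EHLMO15} & Arbitrary & Below $3/2$ & $\Omega(\sqrt n)$\\
\cite{BS15} & Arbitrary & $1+\eps$ & $\Omega(n^{1-O(\eps)})$\\
\midrule
Theorem~\ref{thm:main}(a) & Arbitrary & $\alpha$ &
 $\ge\min\{n^{1-\eps},\Delta^{\Omega(\log\Delta/\log(\alpha\log\Delta))}\}$\\
Theorem~\ref{thm:main}(b) & Arbitrary & $\alpha\ge144$ &
 $\le\Delta^{O(\log\Delta/\log\alpha)}\log n$\\
\bottomrule
\end{tabular}
\caption{Space bounds for matching size in one insertion-only pass.}
\label{tab:comparison}
\end{table}

\paragraph{Computational model.}
The algorithm knows $n$, $\Delta$, and $\alpha$. The lower bound charges
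only for the state kept between consecutive edges. Transitions may
depend arbitrarily on the stream position and on a read-only random
string of unlimited length. The algorithm in part~(b) is uniform and
uses only fresh random bits.

\paragraph{Main ideas.}
We start from two graphs with very different matching sizes and the same
radius-$R$ neighborhoods. Copies of one of them are mixed with a sparse
random background. While a copy is arriving, the algorithm cannot tell
its edges from the background, so it must explore blindly. We prove
that, whatever an algorithm computes, its information about a given copy
is confined to a bounded number of small balls, except with probability
far below $1/n$. Such balls do not distinguish the two graphs. The
resulting statement, Theorem~\ref{thm:hide}, does not mention matchings.

\subsection{Related work}

\paragraph{Arbitrary-order estimation.}
The lower bounds of Esfandiari, Hajiaghayi, Liaghat, Monemizadeh, and
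Onak~\cite{EHLMO15} and of Bury and Schwiegelshohn~\cite{BS15} concern
factors below $3/2$. Assadi, Khanna, and Li~\cite{AKL17} proved lower
bounds for factors near one, and for large factors when deletions are
allowed. For bounded arboricity, Cormode, Jowhari, Monemizadeh, and
Muthukrishnan~\cite{CJMM17} and McGregor and Vorotnikova~\cite{MV18}
count edges that have few later neighbors. Their approximation factor
grows with the arboricity. Our algorithm iterates their idea of looking
only at later edges. Assadi, Jiang, and Xiang~\cite{AJX26} showed that
factor two is optimal for \emph{finding} a matching in one
semi-streaming pass.

\paragraph{Local algorithms.}
Kuhn, Moscibroda, and Wattenhofer~\cite{KMW16} proved that a constant
approximation needs $\Omega(\log\Delta/\log\log\Delta)$ distributed
rounds. Our pair of graphs is a version of the degree-padding
construction of~\cite{KMNT20}. The closest precedent for part~(a) is the
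work of Azarmehr, Behnezhad, Ghafari, and Sudan~\cite{ABGS25}. They
proved a $\Delta^{\Omega(\log\Delta/\log\log\Delta)}$ query lower bound
for non-adaptive local computation algorithms, which matches the
simulation of Parnas and Ron~\cite{PR07}. The idea of hiding useful
edges among edges to a small set of dummy vertices also comes from this
literature~\cite{PR07}. A streaming algorithm sees every edge and may
keep any function of them, so query bounds do not apply to it.
Section~\ref{sec:one} supplies the argument for such algorithms. The
rule of raising and lowering weights in part~(b) follows
Ghaffari~\cite{Ghaffari16} and Bar-Yehuda, Censor-Hillel, Ghaffari, and
Schwartzman~\cite{BCGS17}.

\section{Our approach and techniques}\label{sec:techniques}

\subsection{A background with a small cover}

Let $F_0$ have a small vertex cover, let $F_1$ have a large matching, and
suppose their neighborhood statistics agree. The stream consists of
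periods. Each period uses a common random set $W$ and a much smaller set
of fresh vertices, $N$ vertices in all. It contains copies of $F_b$ on
fresh vertices and a random graph of average degree $\Theta(D)$ on all
$N$ vertices. Almost every random edge meets $W$. After enough periods,
$W$ is small compared with the union of the copies, so the matching size
reveals $b$.

The stream contains roughly $N$ copies, and we change them from $F_0$ to
$F_1$ one at a time. Each change must therefore have an effect much
smaller than $1/N$. An algorithm with $N^{1-\eps}$ bits stores some edge
of a given copy with far larger probability. We must understand what it
can store, and show that these contributions cancel exactly.

\subsection{Locating the information in the memory states}

Each edge of a copy arrives in a separate block of the period. The
likelihood of the memory states at block boundaries is then a product
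with one factor per edge. We split every factor into a constant part and
a remainder, and call an edge \emph{flagged} when the remainder is
chosen. Flagged edges play the role of stored edges, without any
assumption on how the algorithm works.

We then show that the flagged edges lie in few balls of radius about
$r$, where $D^r$ is a large power of $N$. The obstacle is that the copy
has cycles, and an observer of the whole period could use them to find
it. We therefore stop when $k$ mutually distant edges have been flagged.
Until then all flags lie in a forest, and the factors outside that
forest can be dropped. A planted forest does not stand out in the
background. A second-moment bound shows that its distant vertices remain
almost independent and uniform, even given the whole period. They are
unlikely all to land in the small set that the states describe.

\subsection{Looking only at later edges}

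After sampling an edge, a one-pass algorithm can collect everything
reachable from it along short chains of later edges. It cannot recover
earlier edges, so it cannot simply run a distributed algorithm. We raise
or lower the weight of each edge according to the load of the later
edges at its endpoints. The weights need not form a fractional matching,
but their total, averaged over $O(\log\Delta/\log\alpha)$ rounds,
approximates $\nu(G)$.

\section{Locally equivalent graphs}\label{sec:local}

The radius-$\varrho$ \emph{ball} of a tuple of vertices is the subgraph
induced by the vertices within distance $\varrho$ of some entry. Its
\emph{type} is its isomorphism class, with the entries marked in order.
Two graphs are \emph{$R$-equivalent} if every type of radius-$R$ ball of
a single vertex occurs equally often in them. For $R\ge1$ they then have
the same numbers of vertices and edges.

The first lemma is Hanf's locality argument; see
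\cite[Chapter~4]{Libkin04}.

\begin{lemma}[Several balls]\label{lem:hanf}
If $F_0,F_1$ are $R$-equivalent and $3^j(\varrho+1)\le R$, then some
bijection between their $j$-tuples preserves the type of the
radius-$\varrho$ ball.
\end{lemma}
\begin{proof}
The case $j=0$ is trivial. By induction, pair the $(j-1)$-tuples so that
paired tuples have isomorphic balls of radius $3\varrho+1$. Fix a pair
and an isomorphism. It pairs the vertices within distance $2\varrho+1$
of the tuples. This preserves both the radius-$\varrho$ type of such a
vertex and that of the tuple extended by it. The remaining vertices
therefore have equal counts of each radius-$\varrho$ type, and we pair
them by type. Their balls are disjoint from, and not adjacent to, the
radius-$\varrho$ ball of the tuple. So the extended tuples again have
equal types.
\end{proof}

The next construction is essentially that of~\cite{KMNT20}, with
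Margulis's groups~\cite{Margulis82} used for the girth. We include the
proof because we need the size bound.

\begin{lemma}[The two graphs]\label{lem:gadget}
For every integer $R\ge1$ and every $0<\xi\le1/4$ there are
$R$-equivalent simple graphs $F_0,F_1$ of girth greater than $2R+1$,
with $f$ vertices, $M$ edges, and maximum degree at most $d$, where
\[
 d\le(R/\xi)^{O(R)},\qquad f,M\le(R/\xi)^{O(R^2)}.
\]
The graph $F_0$ has a vertex cover of size at most $\xi f$, and
$\nu(F_1)\ge f/4$.
\end{lemma}
\begin{proof}
Put $t=R+1$ and $\beta=\lceil t/\xi\rceil$. We first build two
multigraphs. Each has two halves. A half has $\beta$ vertices of level
zero and one vertex of each level $1,\ldots,t$.

In multigraph $0$, join each level-zero vertex to the level-one vertex
of its half. In multigraph $1$, instead match the level-zero vertices
across the halves, and join the two level-one vertices by $\beta$
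parallel edges. Put $d_1=1$ and $d_2=\beta$. The other edges are the same
in both multigraphs. For $i=1,\ldots,t-1$ and in each half, join the
vertex of level $i+1$ to every vertex of level less than $i$ by
$d_{i+1}-d_i$ parallel edges, and put
\[
 d_{i+2}=(\beta+i-1)(d_{i+1}-d_i).
\]
Induction gives $2d_i\le d_{i+1}\le(\beta+t)d_i$. It also shows that, in
the subgraph induced by levels at most $i$, vertices of level less than
$i$ have degree $d_i$ and vertices of level $i$ have degree $d_{i+1}$.
The maximum degree is thus at most $(\beta+t)^t$.

All vertices have the same depth-zero \emph{view}. The depth-$(j+1)$
view of a vertex is the multiset of the depth-$j$ views of its
neighbors, counted with edge multiplicity. We claim that, for
$j\le t-1$, the depth-$j$ view depends only on
$\max\{\text{level},t-j\}$, and not on the multigraph. Suppose this holds
for $j$, where $i=t-j\ge2$. Every vertex of level less than $i$ has $d_i$
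edges to levels at most $i$, and $d_{a+1}-d_a$ edges to level $a+1$ for
each $a\ge i$. These vertices therefore share one depth-$(j+1)$ view. A
vertex of level at least $i$ has the same edges in both multigraphs, and
the halves are symmetric. This proves the claim. In particular,
corresponding vertices have equal depth-$R$ views.

Both multigraphs have the same number $M_0\le(\beta+t)^{t+1}$ of edges.
Number and orient these edges. The matrices
$A=\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$A^{\mathsf T}$ freely generate a free group (Sanov's theorem). Hence so
do $g_i=A^iA^{\mathsf T}A^{-i}$ for $1\le i\le M_0$. The absolute row
sums of $g_i^{\pm1}$ are at most $27M_0^2$. Let $p$ be the least prime
greater than $(27M_0^2)^{2R+1}+1$. No nonempty reduced word of length at
most $2R+1$ in the $g_i$ is the identity modulo $p$.

Replace each vertex $u$ by $\{u\}\times\mathrm{SL}_2(\mathbb F_p)$.
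Replace edge number $i$, from $u$ to $v$, by all edges
$\{(u,x),(v,xg_i)\}$. The resulting graphs $F_0,F_1$ are simple, have
girth greater than $2R+1$, and satisfy the size bounds. They inherit the
views. Each radius-$R$ ball is a tree, which is recovered from the
depth-$R$ view by removing, at every node, one branch corresponding to
its parent. So $F_0,F_1$ are $R$-equivalent. In $F_0$ the vertices of
positive level form a cover. In $F_1$ the vertices of level zero are
perfectly matched.
\end{proof}

\section{Hiding one copy}\label{sec:one}

In this section and the next, fix $0<\eps\le1/2$ and put
$k=\lceil100/\eps\rceil$. Let $r\ge1$ be an integer and
$R=8\cdot27^kr$. Let $F_0,F_1$ be \emph{any} $R$-equivalent simple
graphs of girth greater than $2R+1$, with $f$ vertices, $M\ge1$ edges,
and maximum degree at most $d$. Assume
\begin{equation}\label{eq:standing}
 f,M,D\le N^{\eps/100},\qquad
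 D\ge12d^3N^{k/r}\log N,\qquad s\le N^{1-\eps}.
\end{equation}
The integer $N$ is large in terms of $\eps$, and implicit constants
depend only on $\eps$. Put $q=\lceil DN/M\rceil$, so that
$DN\le qM\le2DN$ and $q\ge N^{1-\eps/100}$. We use the Chernoff bound
in the following form: a sum of independent indicators with mean $\mu$
is at least $y\ge6\mu$ with probability at most $2^{-y}$.

\paragraph{The experiment.}
Fix sets $V\subseteq U$ with $|U|=N$ and $|V|\ge N/2$, and an integer $x$
with $N^{1-\eps/10}\le x\le|V|$. For $F\in\{F_0,F_1\}$, proceed as
follows.
\begin{enumerate}
\item Choose a uniform $x$-element set $X\subseteq V$. The initial state
$\sigma_0$ is a function of $X$.
\item Choose a uniform injection $\theta:V(F)\to X$, with image $S$. List
the edges of $F$ in uniform order $e_1,\ldots,e_M$, with independent
uniform orientations. Put $a_i=\theta(e_i)\in U^2$.
\item For $i=1,\ldots,M$, form a block $H_i$ of $q$ independent uniform
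pairs from $U^2$. \emph{Plant} $a_i$ by writing it over a uniformly chosen
entry. The state $\sigma_i$ is a function of $H_i$ and the earlier
states.
\end{enumerate}
Every state has $s$ bits, and the functions do not depend on $F$. Write
$\tau_i=(\sigma_0,\ldots,\sigma_i)$ and $\tau=\tau_M$.

\begin{proposition}[One copy]\label{prop:one}
The laws of $(X,\tau)$ for $F=F_0$ and $F=F_1$ have total variation
distance $O(N^{-2})$.
\end{proposition}

\subsection{Reference laws and flags}

Fix $F$ and let $P$ be the law of the experiment with $X$ omitted. Define
a reference law $Q$ as follows. The state $\sigma_0$ has its true
marginal, $\theta$ is a uniform injection into $V$, the edge list is
uniform, and nothing is planted. These variables and the blocks are
independent. For $T\subseteq E(F)$, obtain $P_T$ from $Q$ by planting
$a_i$ exactly when $e_i\in T$. Write $P^*=P_{E(F)}$. Then $P$ has density
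\[
 \rho(\sigma_0,S)=\frac{\Prb(S\subseteq X\mid\sigma_0)}{\pi},
 \qquad \pi=\binom xf\Big/\binom{|V|}f,
\]
with respect to $P^*$, where $S$ is held fixed in the numerator. The
first lemma shows that the initial state says little about the location
of the copy.

\begin{lemma}[The initial state]\label{lem:initial}
We have $\E_{P^*}[\rho^2]\le12$.
\end{lemma}
\begin{proof}
Let $X,X'$ be conditionally independent copies given $\sigma_0$.
Averaging over the uniform set $S$ gives
$\E[\rho^2]\le\pi^{-2}\E[(|X\cap X'|/|V|)^f]$. Also
$\pi\ge\frac12(x/|V|)^f$, since $f^2\le x/2$. The outcomes with
$|X\cap X'|\le(1+1/f)x^2/|V|$ therefore contribute at most $4e$.

For fixed $X$ and uniform $X'$, Hoeffding's inequality for sampling
without replacement bounds the probability of the other outcomes by
$\exp(-2x^3/(f|V|)^2)\le\exp(-N^{1-\eps/3})$. Conditioning $X'$ on a
state multiplies this by at most the reciprocal of that state's
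probability. After averaging over states, these outcomes contribute at
most $N^{2f}2^s\exp(-N^{1-\eps/3})=o(1)$.
\end{proof}

Relative to a uniform block, a block with $a$ planted has density
\[
 \Lambda_i(a)=\frac{N^2}{q}\,\#\{\text{entries of $H_i$ equal to }a\}\le N^2.
\]
For $i\ge1$, call a value of $\sigma_i$ \emph{rare} if its
$Q$-probability given $\tau_{i-1}$ is below $2^{-s}N^{-10}$. Replace
every rare value by the most likely value. This changes the experiment
with probability at most $MN^{-8}$, so we assume from now on that rare
values do not occur.

Put $L_i(a)=\E_Q[\Lambda_i(a)\mid\tau_i]$. Planting $a$ multiplies the
conditional probability of $\sigma_i$ by $L_i(a)$, and
\begin{equation}\label{eq:mean}
 \E_Q[L_i(a)\mid\tau_{i-1}]=1.
\end{equation}
The function $L_i/N^2$ is the $Q$-law, given $\tau_i$, of a uniformly
chosen entry of $H_i$. The conditional law of the whole block has
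relative entropy at most $s+10\log N$ from the uniform law. By
superadditivity and convexity, one random entry has relative entropy at
most $(s+10\log N)/q$. With $\eta=N^{-\eps/8}$, Pinsker's inequality
gives
\[
 N^{-2}\sum_{a\in U^2}|L_i(a)-1|\le\eta^3/2.
\]
Thus at most $\eta^2N^2/2$ pairs satisfy $|L_i(a)-1|>\eta$. Let $C_i$ be
the set of vertices that lie in more than $\eta N$ of these pairs. Let
$B_i$ consist of these pairs and all pairs that meet $C_i$. Both sets
are determined by $\tau_i$, and
\begin{equation}\label{eq:marked}
 \begin{gathered}
 |C_i|\le\eta N,\qquad |B_i|\le3\eta N^2,\\
 \text{each $u\notin C_i$ forms a pair of $B_i$ with at most $2\eta N$ vertices.}
 \end{gathered}
\end{equation}

Define
\[
 K_i(a)=L_i(a)-(1-\eta)\ind\{a\notin B_i\}.
\]
Since $|L_i-1|\le\eta$ outside $B_i$,
\begin{equation}\label{eq:K}
 0\le K_i(a)\le L_i(a)\bigl(\ind\{a\in B_i\}+2\eta\bigr).
\end{equation}
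Under $P$ or $P^*$, \emph{flag} each edge $e_i$ independently with
probability $K_i(a_i)/L_i(a_i)$. Let $I$ be the set of flagged indices.
The $P^*$-probability of a value of $(\tau,\theta,e_1,\ldots,e_M,I)$ is
the $Q$-probability of $(\tau,\theta,e_1,\ldots,e_M)$ times
\begin{equation}\label{eq:product}
 \prod_{i\in I}K_i(a_i)\ \prod_{i\notin I}(1-\eta)\ind\{a_i\notin B_i\}.
\end{equation}
Under $P$ there is the further factor $\rho(\sigma_0,S)$. If only the
states and flags through time $t$ are recorded, the same formula holds
with $i\le t$.

\subsection{A planted forest}

The next lemma uses no bound on the memory during the blocks. It says
that distant vertices of a planted forest are spread out even when all
blocks are known.

\begin{lemma}[Distant vertices]\label{lem:forest}
Let $T\subseteq E(F)$ be a forest, and let $v_1,\ldots,v_k$ have pairwise
distances greater than $r$ in $F$. Let $\Gamma$ be the density of the
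$P_T$-law of $(\sigma_0,H_1,\ldots,H_M,\theta(v_1),\ldots,\theta(v_k))$
with respect to its $Q$-law. Then $\E_Q[\Gamma^2]\le e^{2k+1}$.
\end{lemma}
\begin{proof}
Call $v_1,\ldots,v_k$ \emph{pinned}. The density $\Gamma$ is the average
of $\prod_{i:e_i\in T}\Lambda_i(a_i)$ over the edge list and over the
injections with the given values on the pinned vertices. Take two
independent such choices, and mark the second by primes. Since
\[
 \E_Q[\Lambda_i(a)\Lambda_i(a')]=1-\frac1q+\frac{N^2}q\ind\{a=a'\},
\]
independence of the blocks gives
\begin{equation}\label{eq:overlap}
 \E_Q[\Gamma^2]\le\sum_{J\subseteq T}(N^2/q)^{|J|}\,
 \Prb(a_i=a_i'\text{ whenever }e_i\in J).
\end{equation}

Fix $J$ and the first choice. On the event in~\eqref{eq:overlap}, the
map $\phi=(\theta')^{-1}\circ\theta$ embeds $J$ in $F$. It fixes pinned
vertices and sends unpinned vertices to unpinned vertices. There are at
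most $d^{|J|}f^{c_0}$ possible maps $\phi$, where $c_0$ counts the
components of $J$ with no pinned vertex. A given $\phi$ prescribes one
value of $\theta'$ for each unpinned vertex of $J$. Each value has
conditional probability at most $4/N$. The map also prescribes the
positions and orientations of $|J|$ edges in the second list, which has
probability
\[
 2^{-|J|}\frac{(M-|J|)!}{M!}\le\Bigl(\frac e{2M}\Bigr)^{|J|}.
\]
A component with $j$ edges and $p$ pinned vertices has $j+1-p$ unpinned
vertices. Since $qM\ge DN$, the term of $J$ is at most the product, over
its components, of the weights
\[
 (6d/D)^j\,(4/N)^{1-p}f^{\ind\{p=0\}}.
\]
Consequently~\eqref{eq:overlap} is at most the exponential of the total
weight of all subtrees of $T$ with at least one edge.

At most $d^{2j}$ subtrees with $j$ edges contain a given vertex, because
each is traced by a closed walk of length $2j$. Put $\lambda=6d^3/D$, so
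that $\lambda\le\frac12N^{-k/r}$. Subtrees with $p=0$ have total weight
at most $8\lambda f^2/N\le1$. Those with $p=1$ have total weight at most
$2k\lambda\le k$. A subtree with $p\ge2$ has more than $r$ edges, so
these have total weight at most $2kN^k\lambda^{r+1}\le k$.
\end{proof}

\subsection{The exposed vertices lie in few balls}

The distance between two edges is the least distance between their
endpoints. Scan the flagged edges in order of arrival, and
\emph{select} an edge if its distance in $F$ from every previously
selected edge exceeds $r$.

\begin{lemma}[Few selected edges]\label{lem:flags}
Under $P^*$, at least $k$ edges are selected with probability
$O(N^{-4})$.
\end{lemma}
\begin{proof}
Fix the first $k$ selected edges $c_1,\ldots,c_k$ and the time $t$ of
the last one. There are at most $M^{k+1}$ choices. Let $T$ consist of
the edges within distance $r$ of some $c_j$. It is a union of $k$
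connected graphs of diameter at most $2r+3$. A shortest cycle in $T$
would preserve distances in $T$, so each of these graphs would contain
at most $4r+7$ of its vertices. This contradicts the girth of $F$. Hence
$T$ is a forest.

On the event under consideration, all $c_j$ are flagged by time $t$, and
no edge outside $T$ is flagged by time $t$. Apply~\eqref{eq:product}
through time $t$. An edge outside $T$ contributes a factor at most one.
An edge of $T$ other than the $c_j$ contributes $L_i(a_i)$ after we sum
over its flag. For the $c_j$ use~\eqref{eq:K}. By~\eqref{eq:mean},
inserting $L_i(a_i)$ for the edges of $T$ after time $t$ does not change
the expectation. The probability of the event is therefore at most
\begin{equation}\label{eq:stopped}
 \E_{P_T}\Bigl[\prod_{i:\,e_i\in\{c_1,\ldots,c_k\}}
 \bigl(\ind\{a_i\in B_i\}+2\eta\bigr)\Bigr].
\end{equation}

Given $\tau_{i-1}$, there are at most $2^s$ possibilities for $B_i$.
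By~\eqref{eq:marked}, the Chernoff bound, and $\Lambda_i\le N^2$, the
$P_T$-probability that some $H_i$ has more than $18\eta q$ entries in
$B_i$ is at most $MN^22^{s-18\eta q}\le2^{-\sqrt N}$. If this happens,
put $Y=\varnothing$. Otherwise let $Y$ be the set of vertices that occur,
for some $i$, in an entry of $H_i$ belonging to $B_i$. The set $Y$ is
determined by $\sigma_0$ and the blocks, and $|Y|\le72\eta DN$.

Choose an endpoint $v_j$ of each $c_j$. A planted pair is an entry of
its block. So Cauchy--Schwarz and Lemma~\ref{lem:forest}
bound~\eqref{eq:stopped} by
\[
 \E_Q\Bigl[\Gamma\prod_{j=1}^k\bigl(\ind\{\theta(v_j)\in Y\}+2\eta\bigr)\Bigr]
 +2^{k-\sqrt N}
 \le e^{k+1}(600\eta D)^{k/2}+2^{k-\sqrt N}.
\]
Here we used that $\theta$ is uniform and independent of $Y$ under $Q$.
After multiplication by $M^{k+1}$, the exponent of $N$ in the first term
is at most
\[
 \frac{(k+1)\eps}{100}-\frac k2\Bigl(\frac\eps8-\frac\eps{100}\Bigr)<-4.
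 \qedhere
\]
\end{proof}

The states can also certify that certain pairs are absent. This is the
role of the indicators in~\eqref{eq:product}, and we account for it
next. Put $C=\bigcup_iC_i$, and call a pair of distinct vertices
\emph{marked} if it belongs to some $B_i$. Let $Z_1$ be the set of
endpoints of the pairs $a_i$ with $i\in I$. Let $Z_0$ consist of
$S\cap C$ and the endpoints of the marked pairs contained in
$S\setminus C$. The vertices of $Z=Z_0\cup Z_1$ are \emph{exposed}.
Every marked pair contained in $S$ has an exposed endpoint.

\begin{lemma}[Other exposed vertices]\label{lem:other}
We have $P^*(|Z_0\setminus Z_1|\ge2k)=O(N^{-4})$.
\end{lemma}
\begin{proof}
Properly two-color a spanning forest of the graph of marked pairs on
$S\setminus C$, and color $S\cap C$ arbitrarily. If
$|Z_0\setminus Z_1|\ge2k$, then $k$ vertices of this set have the same
color. Their preimage $A\subseteq V(F)$ meets no flagged edge. Moreover,
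$\theta(A)$ is contained in
\[
 Y_A=C\cup\{y:\ y\text{ forms a marked pair with a vertex of }
 \theta(V(F)\setminus A)\setminus C\}.
\]
By~\eqref{eq:marked}, $|Y_A|\le3fM\eta N$.

Fix a $k$-element set $A$. Condition on $\tau$, the edge list, a value of
$I$ for which no flagged edge meets $A$, and $\theta$ outside $A$. This
fixes $Y_A$. By~\eqref{eq:product}, the restriction $\theta|_A$ is
uniform among the maps in $V^A$ that make $\theta$ injective and satisfy
$a_i\notin B_i$ whenever $e_i$ meets $A$.

At least half of all maps qualify. Indeed, if $e_i$ joins $A$ to a
vertex $w\notin A$, then $\theta(w)\notin C_i$, because $e_i$ is not
flagged. Thus~\eqref{eq:marked} shows that a uniform map violates any one
edge condition with probability at most $12\eta$. It violates
injectivity with probability at most $2kf/N$, and
$12M\eta+2kf/N\le1/2$. The conditional probability of
$\theta(A)\subseteq Y_A$ is therefore at most $2(6fM\eta)^k$. Summing
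over $A$ gives $2(6f^2M\eta)^k=O(N^{-4})$.
\end{proof}

\subsection{Cancellation}

\begin{proof}[Proof of Proposition~\ref{prop:one}]
Let $G$ be the graph on $S$ with edges $a_1,\ldots,a_M$. Scan $Z$ in a
fixed order of $U$. Make a vertex a \emph{center} if its distance in $G$
from every earlier center exceeds $2r+4$. Let $\mathcal B$ be the event
that there are at least $3k$ centers.

Outside the events of Lemmas~\ref{lem:flags} and~\ref{lem:other}, the set
$Z$ is covered by fewer than $3k$ balls of radius $r+2$ around single
vertices. Each contains at most one center. Hence
$P^*(\mathcal B)=O(N^{-4})$. Lemma~\ref{lem:initial} and Cauchy--Schwarz
give $P(\mathcal B)=O(N^{-2})$ for both choices of $F$.

Fix a value $o$ of $(\tau,S,I,(a_i)_{i\in I})$. It determines $Z$. We
claim that $P(o,\text{ not }\mathcal B)$ is the same for $F_0$ and $F_1$.
Let $\mathcal E_o$ be the event that $a_i$ has its prescribed value for
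$i\in I$ and that $a_i\notin B_i$ for $i\notin I$.
By~\eqref{eq:product},
\[
 P(o,\text{ not }\mathcal B)=\omega(o)\sum_{\bar z:\,|\bar z|<3k}
 \Prb(\mathcal E_o\text{ holds and the sequence of centers is }\bar z).
\]
The factor $\omega(o)$ does not depend on $F$. The probability on the
right is over a uniform bijection $\theta:V(F)\to S$ and a uniform edge
list.

Fix $\bar z$. Consider its radius-$(2r+5)$ ball in $G$, together with
the vertex names and the indices and orientations of its edges. This
labeled ball determines whether the sequence of centers is $\bar z$. If
it is, the ball contains every edge that meets $Z$. It then also
determines $\mathcal E_o$, because prescribed pairs and marked pairs in
$S$ meet $Z$.

The tuple $\theta^{-1}(\bar z)$ is a uniform tuple of distinct vertices.
By Lemma~\ref{lem:hanf} and $3^{3k}(2r+6)\le R$, the type of its ball has
the same law in $F_0$ and $F_1$. Given the tuple, the other names, the
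indices, and the orientations are uniform. The labeled ball therefore
has the same law for both graphs, which proves the claim.

Summing over $o$ shows that the two laws of $(S,\tau)$ are at distance
$O(N^{-2})$. Given $(S,\tau)$, the set $X$ is uniform among the
$x$-element sets that contain $S$ and produce $\sigma_0$. This
conditional law does not depend on $F$, so the same bound holds for
$(X,\tau)$.
\end{proof}

\section{From one copy to a stream}\label{sec:stream}

We first allow loops and parallel edges. Section~\ref{sec:parameters}
removes them.

\begin{theorem}[From local equivalence to streaming]\label{thm:hide}
Assume the hypotheses of Section~\ref{sec:one}, and let
$N^{-\eps/100}\le\xi\le1$. There are an integer $h^*\ge1$, a number
$\Delta_0=O(D^2/\xi^2)$, and random edge streams
$\mathcal G_0,\mathcal G_1$ on a common set of at most $5N/\xi$ vertices
with the following properties.
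\begin{enumerate}[label=(\roman*)]
\item The stream $\mathcal G_b$ consists of $h^*$ vertex-disjoint copies
of $F_b$ and additional background edges.
\item With probability at least $0.99$, some set of at most $\xi h^*f$
vertices meets every background edge, the maximum degree is at most
$\Delta_0$, and there are at most $\Delta_0^2$ pairs of parallel edges.
\item The output laws of any randomized one-pass $s$-bit algorithm on
$\mathcal G_0$ and $\mathcal G_1$ have total variation distance
$O(N^{-1/2})$.
\end{enumerate}
\end{theorem}
\begin{proof}
Put
\[
 h=\Bigl\lfloor\frac{\xi N}{10^4Df}\Bigr\rfloor,\qquad
 \kappa=\Bigl\lceil\frac{2N}{\xi hf}\Bigr\rceil=O(D/\xi^2),\qquad
 h^*=\kappa h,\qquad \Delta_0=100D\kappa.
\]
Take $N+2(\kappa-1)hf\le5N/\xi$ vertices. Partition them uniformly into a
set $W$ of size $N-2hf$ and sets $X_1,\ldots,X_\kappa$ of size $2hf$.

The stream has $\kappa$ periods. For period $p$, embed $h$ disjoint
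copies of $F_b$ uniformly in $X_p$. Give each copy an independent uniform
edge order and uniform orientations. The period has $M$ blocks. Block
$i$ contains the $i$th edge of every copy and $q-1$ independent uniform
pairs from $(W\cup X_p)^2$, all in uniform order. This gives~(i).

We have $|W|\le\xi h^*f/2$. The expected number of background edges that
avoid $W$ is at most
\[
 \kappa\cdot2DN\cdot(2hf/N)^2\le8\cdot10^{-4}\,\xi h^*f.
\]
Except with probability $0.002$, there are at most $\xi h^*f/2$ of them.
Adding one endpoint of each to $W$ gives the cover. The background
degree of a vertex has mean at most $4D\kappa$, and it reaches
$24D\kappa$ with probability at most $2^{-24D\kappa}\le N^{-24}$. The
copies add at most $d\le D$ to any degree. Finally, the stream has at
most $3DN\kappa$ edges. Two of them, not both from copies, are parallel
with probability at most $2/N^2$. The expected number of parallel pairs
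is thus at most $9D^2\kappa^2\le0.001\,\Delta_0^2$. Markov's inequality
completes the proof of~(ii).

For~(iii), change the copies from $F_0$ to $F_1$ one at a time. Consider
the change of a copy in period $p$. Fix the algorithm's random string,
the sets $X_{p'}$ for $p'\ne p$, and all other copies with their stream
positions. In each period $p'\ne p$, also fix the background edges, with
endpoints specified by their ranks in $W\cup X_{p'}$.

The set $U=W\cup X_p$ is now fixed. Let $V$ be obtained from $U$ by
deleting the other $h-1$ copies of period $p$. The set $X=X_p\cap V$ is a
uniform subset of $V$ of size $(h+1)f\ge N^{1-\eps/10}$, and
$W=V\setminus X$. The memory state at the start of period $p$ is a
function of $X$. The unfixed entries of the period are distributed
exactly as the blocks in Section~\ref{sec:one}. The output is a function
of $X$ and the state at the end of the period. By
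Proposition~\ref{prop:one}, the change moves the output law by
$O(N^{-2})$. There are $h^*\le5N/\xi\le N^{3/2}$ changes.
\end{proof}

\section{The one-pass estimator}\label{sec:upper}

Let $144\le\alpha\le\Delta$, and let $G$ have $m\ge1$ edges and matching
size $\nu$. On the empty stream the algorithm outputs zero. In this
section put
\[
 g=\lfloor\alpha/72\rfloor\ge2,\qquad R=3(\lceil\log_g\Delta\rceil+1).
\]
Start from the weights $x_e^0=1/\Delta$. An edge $e$ is \emph{free} in
round $j$ if, at each of its endpoints, the total $x^j$-weight of $e$ and
the later edges at that endpoint is at most one. Otherwise it is
\emph{blocked}. Set
\[
 x_e^{j+1}=\begin{cases}g\,x_e^j,&e\text{ free},\\
 x_e^j/g,&e\text{ blocked},\end{cases}
 \qquad\qquad z_e=\frac1R\sum_{j=0}^{R-1}x_e^j .
\]
A free edge has weight at most one, so no weight exceeds $g$.

\begin{lemma}[Total weight]\label{lem:weight}
We have $\nu/6\le\sum_ez_e\le4g\nu$.
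\end{lemma}
\begin{proof}
Write $|x^j|=\sum_ex_e^j$. The free edges at a vertex have total weight
at most one, by the condition on the earliest of them. Since $G$ has a
vertex cover of size $2\nu$, all free edges together have weight at most
$2\nu$. Hence $|x^{j+1}|\le2g\nu+|x^j|/2$. Also
$|x^0|=m/\Delta\le2\nu$. Induction gives $|x^j|\le4g\nu$.

Suppose $e$ is blocked in $b$ of the rounds $0,\ldots,R-1$. Then
$g^{R-2b}/\Delta=x_e^R\le g$, so $b\ge R/3$. A blocked edge has an
endpoint of weighted degree greater than one, and round $j$ has at most
$2|x^j|$ such vertices. Counting over the edges of a maximum matching
gives $\sum_{j<R}2|x^j|\ge R\nu/3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Count the edges, and maintain $150g\Delta$ independent uniform edge
samples by reservoir sampling. Each sample has its own stored graph.
When an edge becomes the sample, reset that graph to this edge and give
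it depth zero. When a later edge is adjacent to a stored edge of depth
less than $R$, store it. Its depth is one plus the least depth of an
adjacent stored edge. Keep the stored edges in order of arrival.

At the end, run the reweighting process on each stored graph. If a
stored edge has depth less than $R$, then all later edges adjacent to it
are stored, with depth at most one larger. Induction on $j$ shows that
the computed weight in round $j$ is correct for every edge of depth at
most $R-j$. We therefore obtain $z_e$ for each sample $e$.

For a uniform edge, $z_e$ has mean $\mu\ge\nu/(6m)\ge1/(12\Delta)$ and
variance at most $g\mu$. By Chebyshev's inequality, the sample mean
$\widehat\mu$ lies in $[\mu/2,3\mu/2]$ with probability at least $2/3$.
On this event, Lemma~\ref{lem:weight} shows that
$\widehat\nu=m\widehat\mu/(6g)$ lies in $[\nu/(72g),\nu]$.

Each stored graph has $O((2\Delta)^R)$ edges. An edge, its depth, and its
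current weight occupy $O(\log n)$ bits. Since $g\le\Delta$ and
$R=O(\log\Delta/\log\alpha)$, the space bound follows.
\end{proof}

\section{Parameters for the lower bound}\label{sec:parameters}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
We may assume $\eps\le1/2$. We choose constants $c_1$, $c$, and $C$ in
this order, depending only on $\eps$, with $c_1,c\le1$. Put
\[
 \gamma=\log(\alpha\log\Delta),\qquad
 N=\bigl\lfloor\min\{n^{1-\eps},\Delta^{c\log\Delta/\gamma}\}\bigr\rfloor,\qquad
 r=\bigl\lfloor c_1\sqrt{(\log N)/\gamma}\bigr\rfloor,\qquad
 \xi=\frac1{10\alpha}.
\]
Since $\log n\ge\log\Delta\ge C\gamma$, the ratio $(\log N)/\gamma$
exceeds any desired constant once $C$ is large. In particular $N$ is
large and $r\ge1$.

\paragraph{The hidden graphs.}
Apply Lemma~\ref{lem:gadget} with $R=8\cdot27^kr$. We have
$r\le\log\Delta$, so $\log(R/\xi)=O_\eps(\gamma)$. Thus
$\log d=O_\eps(r\gamma)$, while $\log f$ and $\log M$ are
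$O_\eps(r^2\gamma)=O_\eps(c_1^2\log N)$. Fix $c_1$ so that
$f,M\le N^{\eps/100}$. Put
\[
 D=12d^3N^{k/r}\log N,\qquad u=\sqrt{\gamma\log N}.
\]
Then $D$ and $1/\xi$ are at most $2^{O_\eps(u)}$, with a constant that
does not depend on $c$ or $C$. For large $C$ both are at most
$N^{\eps/100}$. Theorem~\ref{thm:hide} therefore applies to every
$s\le N^{1-\eps}$, with $\Delta_0\le2^{O_\eps(u)}$.

\paragraph{A simple bipartite graph.}
Put $w=\lceil100\Delta_0^2\rceil$, and replace each vertex $v$ by
$\{v\}\times\mathbb Z_w\times\{0,1\}$. Discard loops. When any other
edge $(v,v')$ arrives, draw a fresh uniform $y\in\mathbb Z_w$ and insert
the edges
\[
 \{(v,i,j),\,(v',i+y,1-j)\},\qquad i\in\mathbb Z_w,\quad j\in\{0,1\}.
\]
The new graph is bipartite, and degrees do not increase. Two parallel
edges produce a common new edge with probability $1/w$. So, with
probability at least $0.98$, property~(ii) of Theorem~\ref{thm:hide}
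holds and the new graph is simple.

Since $u\le\sqrt c\log\Delta$, a small $c$ gives $\Delta_0\le\Delta$.
For large $C$, the number of vertices is at most
$10wN/\xi\le N2^{O_\eps(u)}\le N^{1+\eps}\le n$. Add isolated vertices
to reach exactly $n$.

\paragraph{The gap.}
Matchings and vertex covers lift to the new graph, with their sizes
multiplied by $2w$. On the event above, its matching size is at least
$2wh^*f/4$ if $b=1$, and at most $2w\cdot2\xi h^*f$ if $b=0$. The ratio
of these bounds is $1/(8\xi)>\alpha$. An $\alpha$-estimator thus
identifies $b$ with probability at least $0.98\cdot2/3>0.65$. The
transformation needs no memory between edges of $\mathcal G_b$. By
Theorem~\ref{thm:hide}(iii), the estimator uses more than
\[
 N^{1-\eps}\ge\min\{n^{1-3\eps},\ \Delta^{(c/3)\log\Delta/\gamma}\}
\]
bits. Renaming $\eps$ and $c$ completes the proof.
\end{proof}

\paragraph{Questions beyond the theorem.}
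For constant $\alpha$, we have not determined whether the exponent of
$\Delta$ is of order $\log\Delta$ or $\log\Delta/\log\log\Delta$. Our
lower bound also stops below $n$ bits, as it must, since $O(n)$ bits
suffice to count a greedy matching. It does not decide whether a
bounded-error estimator with $n\operatorname{polylog}n$ bits can beat
factor two.

\end{document}
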